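\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Closed hypersurfaces of $\R^4$ with Anosov geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Answering a question of Herman, Donnay and Pugh found closed surfaces in $\R^3$ whose geodesic flow is Anosov. In the next dimension, a hypersurface has a plane of nonnegative curvature at every point. We show that there are nevertheless closed embedded hypersurfaces of $\R^4$, of infinitely many diffeomorphism types, whose geodesic flow is Anosov. They are modelled on a billiard with cylindrical obstacles, whose neutral directions are made hyperbolic by small corrugations.
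\end{abstract}

\section{Introduction and notations}

A \emph{closed hypersurface} will mean a compact connected $C^\infty$ submanifold $M \subset \R^{n+1}$ of dimension $n$, without boundary, with the induced metric $g$. Its geodesic flow $\phi_t$ describes a free particle constrained to $M$.

\begin{definition}
The geodesic flow is \emph{Anosov} if the tangent bundle of $T^1M$ has an invariant splitting $E^0 \oplus E^s \oplus E^u$, where $E^0$ is the direction of the flow, such that $D\phi_t|_{E^s}$ and $D\phi_{-t}|_{E^u}$ have norm at most $Ce^{-ct}$ for $t \geq 0$, for some constants $c, C > 0$.
\end{definition}

The classical source of Anosov geodesic flows is negative curvature~\cite{Ano}. A closed surface in $\R^3$ has positive curvature somewhere, but it may contain large regions of negative curvature. For $n \geq 3$, such regions do not exist. Indeed, the plane spanned by two principal directions has curvature $\kappa_i\kappa_j$, the product of the principal curvatures, and among three real numbers there are two whose product is nonnegative. Thus hyperbolicity can only come from the way in which the curvature varies along the geodesics.

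\bigskip \noindent {\bf Notations.} The letters $c$ and $C$ denote positive constants which may change from one line to the next. We write $df^2$ for $df \otimes df$. Geodesics have unit speed, and their velocity is written $v$. We will often use the function
\[ F(r) = re^{-1/r} \text{ for } r > 0, \qquad F(r) = 0 \text{ for } r \leq 0. \]
It is smooth, and $F', F'' > 0$ on $(0, +\infty)$. On each bounded interval, $F' \geq cF$ and $\abs{F^{(k)}} \leq C_k \sqrt F$.

\section{Results}

\subsection{The case of surfaces}

Herman asked whether a closed surface in $\R^3$ can have an Anosov geodesic flow. Donnay and Pugh~\cite{DP} gave examples, made of two large concentric spheres joined by many negatively curved tubes. Donnay and Visscher found a second proof~\cite{DV18}, and recently an explicit example, of genus $17\,288\,843\,803$~\cite{DV26}. They rely on Kourganoff's criterion~\cite{Kou18}, which deduces uniform hyperbolicity from the Riccati equation, for surfaces and for nonflat billiards. The same criterion gives Anosov surfaces of every genus at least $11$ in $\mathbb S^3$~\cite{Kou16b}. Other mechanical Anosov systems come from linkages~\cite{HM, Kou16a}. All these systems have two degrees of freedom.

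\subsection{The case of hypersurfaces of $\R^4$}

Our main result answers Herman's question in the next dimension.

\begin{thm} \label{thmMain}
There exist closed hypersurfaces embedded in $\R^4$ whose geodesic flow is Anosov. Their first Betti number may be taken arbitrarily large.
\end{thm}

To our knowledge, it was not known whether a closed Euclidean hypersurface of dimension at least $3$, even an immersed one, could be free of conjugate points. For comparison, a closed $3$-manifold of nonpositive curvature has no isometric immersion in $\R^5$~\cite{CK}. Our construction gives no explicit constants, and we leave open the case of hypersurfaces of dimension $n \geq 4$.

\subsection{Consequences}

The flows of Theorem~\ref{thmMain} are ergodic~\cite{Ano} and exponentially mixing~\cite{Liv} for the Liouville measure. Since the Anosov property is open, we will also obtain:

\begin{cor} \label{corAppl}
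There is a real polynomial in four variables whose zero set has a smooth compact component of dimension $3$ with Anosov geodesic flow. Moreover, every Riemannian $4$-manifold contains a closed embedded hypersurface with Anosov geodesic flow.
\end{cor}

\subsection{Idea of the construction}

Consider a family of disjoint cylinders in $\R^3$, and replace each of them by the product of a line with a negatively curved funnel which goes into the fourth dimension. The result is a nonpositively curved hypersurface, which behaves like a semi-dispersing billiard. As in~\cite{DP, DV18}, we make it compact by bending it with very large radii. Two difficulties appear which have no counterpart for surfaces.

First, the model is not hyperbolic, so that it cannot absorb the positive curvature created by the bending. It has three kinds of neutral geodesics: long straight lines, geodesics which travel back and forth between parallel funnels, and lines which follow a funnel. We use one corrugation for each kind.

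Secondly, the funnels cannot be joined in pairs, since this would create essential tori. Each of them must be closed by a solid torus, which will be a thin tube around a flat disk. To make these disks disjoint, we show how to bend a thin cone by a large angle without creating conjugate points.

Several ingredients are classical. Corrugations are used to modify a metric as in Nash~\cite{Nas} and Kuiper~\cite{Kui}. The quadratic forms of Section~\ref{sectProof} play the part of the invariant cones of Wojtkowski~\cite{Woj}. The closing of the funnels is a Dehn filling, and the condition that parallel cylinders be separated by transverse ones also appears in the topology of rod complements~\cite{HP, Hui}. Probabilistic constructions of sparse obstacles which block all long segments are known in the study of dense forests~\cite{Alo}.

\subsection{Structure of the paper}

Section~\ref{sectIndex} gives a criterion for the Anosov property. The cylinders are placed in Section~\ref{sectObstacles}, the corrugations are built in Section~\ref{sectCorr}, and the cones are bent in Section~\ref{sectSpikes}. Theorem~\ref{thmMain} is proved in Section~\ref{sectProof}, and Corollary~\ref{corAppl} in Section~\ref{sectAppl}.

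\section{The index criterion} \label{sectIndex}

For a compactly supported vector field $Y$ along a geodesic of $(M,g)$, the index form is
\[ I(Y) = \int \abs{\dot Y}^2 - g(\mathcal R(v,Y)Y, v) \, dt, \]
where $\mathcal R$ is the curvature tensor.

\begin{prop} \label{propIndex}
Let $(M,g)$ be a closed Riemannian manifold. Assume that there is $c > 0$ such that $I(Y) \geq c \int \abs Y^2$ for every geodesic and every compactly supported field $Y$ orthogonal to it. Then the geodesic flow is Anosov.
\end{prop}
\begin{proof}
The index form is positive definite, so there are no conjugate points. By Eberlein's theorem~\cite{Ebe}, the geodesic flow of a closed manifold without conjugate points is Anosov if and only if no nonzero orthogonal Jacobi field is bounded on $\R$. Let $Y$ be such a field, and let $\chi_T(t) = \chi(t/T)$, where $\chi$ has compact support and $\chi(0) = 1$. Then $I(\chi_T Y) = \int \dot\chi_T^2 \abs Y^2$ tends to $0$ as $T \to \infty$, while $\int \chi_T^2 \abs Y^2$ does not.
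\end{proof}

We will compute $I$ with the connection of another metric.

\begin{lemma} \label{lemmaH}
Let $g_0$ be a metric on $M$, with connection $\nabla$ and curvature $\mathcal R_0$. Along a geodesic of $g$, write $Z = \nabla_v Y$ and
\begin{equation} \label{eqH}
H = g(Z,Z) - g(\mathcal R_0(v,Y)Y, v) + 2 (\nabla_Y g)(v, Z) + \tfrac12 (\nabla^2_{Y,Y} g)(v,v).
\end{equation}
Then $I(Y) = \int H \, dt$.
\end{lemma}
\begin{proof}
Consider the curves $t \mapsto \exp^{g_0}(sY(t))$, with velocity $T$. At $s = 0$ we have $\nabla_s T = Z$ and $\nabla_s \nabla_s T = -\mathcal R_0(v,Y)Y$, so that $H = \frac12 \partial_s^2 \, g(T,T)$. Hence $\int H$ is the second variation of the energy for $g$.
\end{proof}

\section{The obstacles} \label{sectObstacles}

\subsection{Sparse sets with finite horizon}

We will use twice the Lov\'asz local lemma~\cite{EL}: if finitely many events have probability at most $p$, if each one is mutually independent of all but $d \geq 1$ of the others, and if $4pd \leq 1$, then with positive probability none of them occurs.

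\begin{lemma} \label{lemmaNet}
Let $D \geq 1$. The following holds for all sufficiently large $L$ and all $R \geq L$. If $A$ is a closed subset of the round sphere or projective plane of radius $R$, there is a $D$-separated set $\mathcal P \subset A$ such that every geodesic arc of length $L$, at least half of which lies in $A$, passes within $1/4$ of $\mathcal P$.
\end{lemma}
\begin{proof}
Take a maximal $1/8$-separated subset of $A$, and mark its points independently with probability $1/2$. Let $\mathcal P$ be the set of marked points with no other marked point within $D$. Each point belongs to $\mathcal P$ with probability at least $c = c(D)$, independently for points more than $2D$ apart. An arc as in the statement contains $cL$ points of $A$ at mutual distances greater than $2D + 1$. So the probability that it does not pass within $1/8$ of $\mathcal P$ is at most $e^{-cL}$.

Now take a maximal $1/8$-separated family of such arcs, for the uniform distance. The event attached to an arc only depends on the marks within $D+1$ of it, so it is independent of all but $CL^4$ of the others. The local lemma applies when $L$ is large.
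\end{proof}

\subsection{The axes}

Apply Lemma~\ref{lemmaNet} with $D = 10$ to a whole projective plane of radius $R_0 = 10L$. We obtain directions $\nu_1, \ldots, \nu_m$ in $\R^3$, which are fixed from now on. On the sphere $S_R \subset \R^3$ of large radius $R$, the \emph{band} $j$ is the set of points whose latitude with respect to the pole $\nu_j$ is at most $1/R_0$ in absolute value. Let $\theta_j \geq 0$ be a fixed smooth function of this latitude, equal to $1$ up to $1/(4R_0)$ and to $0$ beyond $1/(2R_0)$. Then:
\begin{enumerate}
\item At each point, at least three of the $\theta_j$ are equal to $1$. Indeed, every projective line passes within the angle $1/(4R_0)$ of three poles.
\item On the intersection of two bands, their parallels make an angle which is bounded below. Indeed, a tangency would force the two poles to be within the angle $2/R_0$.
\end{enumerate}

The \emph{circles of family $j$} are the parallels of the band $j$ at signed distances
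\[ 1000\,m\,(k + \sin(k/10)), \qquad k \in \Z, \]
from its equator. Consecutive circles are between $900m$ and $1100m$ apart. They cut the sphere into slabs, two of which are caps. A \emph{cell} is a connected component of an intersection of $m$ open $1/2$-neighbourhoods of slabs, one from each family. The cells have diameter at most $D_0$, independently of $R$.

Apply Lemma~\ref{lemmaNet} again, with $D = D_0 + 1000$ and a large $L$, to the set of points of $S_R$ at distance at least $20$ from all the circles. This gives a set $\mathcal P \subset S_R$. Now let
\[ N = S_R \times \big( \R / 20m \lfloor R \rfloor \Z \big). \]
The last coordinate is written $x$, and its direction is called \emph{vertical}. The \emph{levels of family $j$} are the values $x \in 20j + 20m\Z$. The \emph{axes} are the following closed curves of $N$:
\begin{itemize}
\item the vertical curves through the points of $\mathcal P$;
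\item the horizontal curves (circle of family $j$) $\times$ (level of family $j$).
\end{itemize}
Thus there are $m+1$ \emph{types} of axes, and distinct axes are at least $20$ apart.

Near an axis we use coordinates $(X, z) \in \R^2 \times \R$, and we write $r = \abs X$. For a vertical axis, $X$ denotes normal coordinates on $S_R$ and $z = x$. For a horizontal axis at the level $x_0$, we take $X = (n, x - x_0)$, where $n$ is the signed distance to the circle, and $z$ is the longitude, scaled to be the arc length on the axis. The \emph{tube} of an axis is the open set $\{r < 1\}$. For a unit vector $v$, we denote by $\eta$ the length of its component transverse to $\partial_z$.

\subsection{Limits}

A function or tensor on $N$, depending on $R$, is called \emph{bounded} if each of its derivatives, including that of order $0$, is bounded independently of $R$. Take a sequence $R \to \infty$ and base points in $N$. After extraction, $N$ converges to the Euclidean $\R^3$, the axes converge to lines, the $\theta_j$ converge to constants, and the bounded functions under consideration converge smoothly. We call the result a \emph{limit}. The set of limits is compact and invariant under translations. In a limit, two axes are parallel if and only if they have the same type, and the circles become lines of the horizontal plane, which we still call circles.

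\begin{lemma} \label{lemmaLines}
In every limit:
\begin{enumerate}
\item A line which is neither horizontal nor vertical meets two nonparallel tubes.
\item A horizontal line meets a vertical tube, unless its projection is parallel to a circle and within $20$ of it.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The projection of the line is transverse to at least two families $j$ with $\theta_j = 1$. It crosses the circles of such a family at the heights $x_0 + 20m\sigma (k + \sin(k/10 + b_0))$, $k \in \Z$, where $\sigma \neq 0$. It is enough to see that $\sigma(k + \sin(k/10 + b_0))$ is dense modulo $1$.

If $\sigma$ is rational with denominator $q$, the closure contains the interval of radius $\abs\sigma \geq 1/q$ around each multiple of $1/q$. If $\sigma$ is irrational, the closure of $\{(\sigma k, k/10)\}$ in $\R/\Z \times \R/2\pi\Z$ contains a circle subgroup which covers the first factor. On this circle, the map $(a, b) \mapsto a + \sigma \sin(b + b_0)$ has nonzero degree, so it is onto.

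2. If the exception does not occur, the line stays at distance more than $20$ from the circles during more than half of the time. So it passes within $1/4$ of $\mathcal P$.
\end{proof}

Parallel axes are separated by axes of other types, in the following sense. Fix an axis and a unit vector $\xi \in \R^2$. If the axis is vertical, let $\rho_*$ be the smallest $\rho > 0$ such that the point $X = \rho\xi$ lies on a circle. If it is horizontal of family $j$, choose $i \neq j$, and let $\rho_*$ be the smallest $\rho > 0$ such that, at $X = \rho\xi$, either $\abs n = 21$ or $x$ is a level of family $i$. The curve $\{X = \rho_*\xi\}$ is called a \emph{fence}.

\begin{lemma} \label{lemmaFence}
For large $R$, we have $20 \leq \rho_* \leq C$, and no other axis of the same type comes within $5$ of the segment $[0, \rho_*]\xi$. Every arc of length $C$ of the fence (on which $\theta_i \neq 0$, in the horizontal case) contains a point within $1/3$ of an axis of another type.
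\end{lemma}
\begin{proof}
The first statement follows from the spacing of the levels, of the circles and of $\mathcal P$. A vertical fence meets a horizontal axis with period $20m$. A fence at a level of family $i$ crosses the axes of this family with an angle which is bounded below. Finally, on a fence with $\abs n = 21$, each arc of length $L$ is $O(1/R)$-close to a geodesic arc to which Lemma~\ref{lemmaNet} applies, if $L$ was chosen large enough.
\end{proof}

\section{The corrugations} \label{sectCorr}

In this section, all the constants are independent of $R$ and of the limit.

\begin{definition}
In a limit, consider a segment or a line $\gamma$ with direction $v$, together with a unit vector $Y \perp v$. It is \emph{degenerate} if the plane $\operatorname{span}(v, Y)$ contains the direction of every tube met by $\gamma$. For a symmetric $2$-tensor $h$, we write
\[ B_h(\gamma) = \frac12 \int_\gamma (\partial_Y^2 h)(v,v) \, dt. \]
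The length of a segment is written $\abs\gamma$. Its \emph{reduced length} $\abs\gamma'$ is the length which remains after removing its initial and final portions in the sets $\{r < 6\}$, if any.
\end{definition}

\emph{All the tubes met by a degenerate segment are parallel.} Indeed, each of them meets the affine plane $\gamma + \operatorname{span}(v,Y)$ in a strip, and disjoint strips are parallel.

The degenerate segments will carry the neutral Jacobi fields, and $B_h$ will be the change of the index form when $h$ is added to the metric. Our aim is to make it positive.

\subsection{An intrinsic perturbation}

Let $a(r) = F(r - 2)$, and let $\zeta \neq 0$ be a smooth function supported in $[-1,1]$. The Hessian of $X \mapsto a(r)^2$ is nonnegative, and it is positive definite for $r > 2$. We define three bounded tensors on $N$.

\medskip\noindent\emph{The tensor $h_1$.} For each slab, choose a function of the latitude which is equal to $1$ on the slab and supported in its open $1/2$-neighbourhood. Their products give a function $\chi_\Delta$ supported in each cell $\Delta$. If $\Delta$ contains a point $p \in \mathcal P$ (there is at most one), let $a_\Delta = a(\dist(\cdot, p))$. Otherwise, let $a_\Delta = (1 + \dist(\cdot, p)^2)^{1/2}$ for some $p \in \Delta$. Set
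\[ h_1 = \sum_\Delta \ \sum_{x_0 \in 10 + 20\Z} \big( \chi_\Delta \, a_\Delta \, \zeta(x - x_0) \big)^2 dx^2. \]

\noindent\emph{The tensor $h_2$.} On a long arc of a circle, the points within $100$ of another circle or of $\mathcal P$ fill at most half of the length. So we may choose \emph{sites} on each circle, with bounded gaps, at distance at least $100$ from the other circles, from $\mathcal P$ and from one another. For each site $z_0$ on a circle of family $j$, choose $i \neq j$ such that $\theta_i = 1$ at the site. To this site and to each axis above the circle, attach the term
\[ \big( a(r) \, \chi_1(n) \, \chi_2(x) \, \zeta(z - z_0) \big)^2 dz^2. \]
Here $\chi_1 = 1$ for $\abs n \leq 23$ and $\chi_1 = 0$ for $\abs n \geq 24$. The function $\chi_2$ is equal to $1$ between the two consecutive levels of family $i$ which enclose the axis, and is supported within $1/2$ of this interval. Let $h_2$ be the sum of these terms.

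\medskip\noindent\emph{The tensor $h_3$.} Let $\chi_3$ be a function on $S_R$ which vanishes within $21$ of the circles and within $8$ of $\mathcal P$, and which is equal to $1$ where these distances exceed $22$ and $9$. Let $A_j(x) > 0$ be $20m$-periodic, with $A_j'' \geq 1$ at distance at least $1/2$ from the levels of family $j$. Denoting by $n_j$ the signed distance to the equator of the band $j$, set
\[ h_3 = \sum_j \theta_j^2 \, \chi_3^2 \, A_j(x) \, dn_j^2. \]

Let $h = h_1 + h_2 + \Lambda h_3$, where $\Lambda$ is a large constant. Near each axis,
\begin{equation} \label{eqNearAxis}
h = a(r)^2 \sum_{z_0} \zeta(z - z_0)^2 \, dz^2 \qquad \text{for } r \leq 8,
\end{equation}
where the $z_0$ have gaps between $20$ and $C$.

\begin{lemma} \label{lemmaIntrinsic}
If $\Lambda$ is large, there is $c_0 > 0$ such that the lower average of $\frac12 (\partial_Y^2 h)(v,v)$ is at least $c_0$ on every degenerate line, except on the lines which are parallel to an axis and within $5/2$ of it.
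\end{lemma}
\begin{proof}
By Lemma~\ref{lemmaLines}, the line is vertical or horizontal.

If it is vertical, only $h_1$ contributes. If it meets no horizontal tube, the $\chi_\Delta$ are locally constant along it. Otherwise, it meets the tubes of only one family, $Y$ is their direction, and the $\chi_\Delta$ are locally constant in this direction. In both cases $\partial_Y^2 (\chi_\Delta^2 a_\Delta^2) = \chi_\Delta^2 \, \partial_Y^2 (a_\Delta^2) \geq c \chi_\Delta^2$, and one of the $\chi_\Delta$ is equal to $1$.

Now assume that the line is horizontal, so that $h_1$ does not contribute. We first claim that $h_3$ contributes at least $c\chi_3^2$ at each point. If the line meets no vertical tube, $\chi_3$ vanishes near it by Lemma~\ref{lemmaLines}. Otherwise $Y$ is vertical and the line meets no horizontal tube. So for each $j$ with $\theta_j \neq 0$, either $dn_j(v) = 0$ or $A_j''(x) \geq 1$. Since $\sum_j \theta_j^2 \, dn_j(v)^2 \geq c$, the claim follows.

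Assume that the projection of the line is parallel to a circle and within $22$ of it. The only terms of $h_2$ which it meets are attached to this circle. If $\chi_2$ is not locally constant at the height of the line, then the line crosses the tubes of the corresponding family $i$, so that $Y$ is horizontal. Hence each term contributes $\frac12 \chi_2^2 \zeta^2 \, \partial_Y^2 (a^2) \geq 0$. At each site there is a term with $\chi_2 = 1$, and for this term $\partial_Y^2(a^2) \geq c$. The sites have bounded gaps, so the average is bounded below.

In the remaining case, $\chi_3 = 1$ during at least half of the time, and the average is at least $c\Lambda - C$.
\end{proof}

\subsection{Long segments}

Moving a flat hypersurface by $w$ along its normal adds $dw^2$ to the metric. We now replace $h$ by a tensor of this form.

\begin{prop} \label{propw}
There are a bounded function $w$ on $N$ and $c_1, C_1 > 0$ such that:
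\begin{enumerate}
\item Near each axis, $w = a(r) b(z)$ for $r \leq 8$, where $b$ is bounded, and the average of $b'^2$ on each interval of length at least $C$ is at least $c$.
\item Every degenerate segment satisfies $B_{dw^2}(\gamma) \geq c_1 \abs\gamma' - C_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\chi$ be a continuous function with values in $[0,1]$, equal to $1$ for $r \leq 5/2$ and to $0$ for $r \geq 3$. We claim that all degenerate segments satisfy
\[ B_h(\gamma) + c_0 \int_\gamma \chi \geq 0.9 \, c_0 \abs\gamma - C. \]
Otherwise, the uniform measures on longer and longer counterexamples would accumulate on a probability measure on the compact space of limits with a degenerate line through the origin. This measure is invariant under translation along the line, and gives an integral at most $0.9\,c_0$ to $\frac12(\partial_Y^2 h)(v,v) + c_0\chi$. But this function has lower average at least $c_0$ on every degenerate line, by Lemma~\ref{lemmaIntrinsic} and, for the exceptional lines, by~\eqref{eqNearAxis}. This contradicts Birkhoff's theorem.

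If the ends of $\gamma$ are outside the sets $\{r < 6\}$, then $\int_\gamma \chi \leq \abs\gamma/2$, so that
\begin{equation} \label{eqBh}
B_h(\gamma) \geq 0.4 \, c_0 \abs\gamma - C.
\end{equation}

After cutting $h_3$ with a partition of unity made of squares, we may write $h = \sum_\alpha q_\alpha^2 \, dz_\alpha^2$. Here the $q_\alpha$ and $dz_\alpha$ are bounded, and the supports of the $q_\alpha$ have bounded diameter and bounded overlap. Take independent uniform phases $\omega_\alpha \in \R/2\pi\Z$, and set
\[ w = \frac{\sqrt2}{\lambda} \sum_\alpha q_\alpha \sin(\lambda z_\alpha + \omega_\alpha). \]
Statement 1 holds for all phases, by~\eqref{eqNearAxis}. The expectation of $dw^2$ is $h + \lambda^{-2} \sum dq_\alpha^2$. Fix $\lambda$ so that the last term has $C^2$ norm at most $c_0/20$.

Consider a geodesic segment of $N$ of length $L$, with a parallel unit field $Y$, and define $B$ with covariant derivatives. The variable $B_{dw^2}$ depends on $O(L)$ phases, each of which can change it by $O(1)$. By the bounded differences inequality~\cite{McD}, it deviates from its expectation by more than $c_0L/20$ with probability at most $2e^{-cL}$. Moreover, $B/L$ is a Lipschitz function of $(\gamma, v, Y)$ for the uniform distance, with a constant independent of $L$. So it is enough to control a net of fixed mesh, in which each segment shares phases with at most polynomially many others, as a function of $L$. By the local lemma, for a large fixed $L$ and all large $R$, there are phases such that $\abs{B_{dw^2} - B_h} \leq 0.2 \, c_0 L$ on all segments of length $L$. With~\eqref{eqBh}, this proves Statement 2 when the ends of $\gamma$ are outside the sets $\{r < 6\}$.

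Finally, on a segment contained in $\{r \leq 6\}$, the $z$-component of $Y$ is at most $\eta$. Therefore
\[ \partial_Y^2 (dw(v)^2) = v_z^2 \, b'^2 \Hess (a^2)(Y,Y) + O(\eta) \geq -C\eta. \]
Since its length is at most $12/\eta$, such a segment contributes at least $-C$.
\end{proof}

\subsection{Short segments between parallel axes}

A geodesic may be scattered forever from one axis to a nearby parallel one, so we also need positivity on each short segment which joins two axes. We will get it from the inside of the tubes, where our hypersurface will be the graph of a small multiple of
\[ \varphi = \pm F(1 - r). \]
The sign is $+$ for the vertical tubes and $-$ for the horizontal ones, and $\varphi''$ denotes the second derivative in $r$. On such a graph, a normal displacement $W$ changes the metric by a multiple of $-2W \Hess\varphi$.

We would like $W$ to act as a uniformly convex function of $z$, but a bounded function must be concave somewhere. The next lemma allows us to hide the concavity at the fence, although $W$ is supported far from it.

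\begin{lemma} \label{lemmaExtrapolation}
Let $f : \R \to \R$ be bounded with all its derivatives, and let $\rho_*, \sigma_0 > 0$. There are a function $\tilde f$ of the same kind, with the same periods as $f$, and a smooth function $\psi$ supported in $[1/2, 3/4]$, such that
\[ \Big\lvert \int \psi(\rho) \tilde f''(z + \sigma\rho) \, d\rho - f''(z + \sigma\rho_*) \Big\rvert \leq \frac12 \qquad \text{for all } z \in \R \text{ and } \abs\sigma \leq \sigma_0. \]
The bounds on $\tilde f$ and $\psi$ only depend on bounds on $f$, $\rho_*$ and $\sigma_0$.
\end{lemma}
\begin{proof}
Let $\tilde f$ be the convolution of $f$ with a Schwartz approximate identity whose Fourier transform has compact support, such that $\abs{\tilde f'' - f''} \leq 1/4$. By Bernstein's inequality, the $k$-th derivative of $\rho \mapsto \tilde f''(z + \sigma\rho)$ is at most $C^{k+1}$. So its value at $\rho_*$ is within $1/8$ of its Taylor polynomial at $5/8$ of some fixed degree $d$. Take $\psi = \sum_{k \leq d} (5/8 - \rho_*)^k \, \psi_0^{(k)} / k!$, where $\psi_0$ is a smooth probability density supported sufficiently near $5/8$.
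\end{proof}

Given $r_0 > 0$, a \emph{bridge} is a degenerate segment whose ends lie on the cylinders $\{r = r_0\}$ of two distinct axes.

\begin{prop} \label{propW}
There are $r_0 \in (0, 1/20)$ and a bounded function $W$ on $N$, supported in the sets $\{1/2 \leq r \leq 4/5\}$, such that the tensor $dw^2 - 2W\Hess\varphi$ satisfies $B(\gamma) \geq c\abs\gamma' - C$ on every degenerate segment, and $B(\gamma) \geq 1 + c\abs\gamma$ on every bridge.
\end{prop}
\begin{proof}
Since the axes are $20$ apart, a bridge satisfies $\abs\gamma' \geq \abs\gamma/3$, and thus
\begin{equation} \label{eqBridge}
B_{dw^2}(\gamma) \geq c_1\abs\gamma/3 - C_1.
\end{equation}
Let $L_0 = 6(C_1 + 1)/c_1$. For each axis, consider the directions $\xi$ of the axes of the same type which lie within $L_0 + 1$ of it. Their number is bounded. The function $W$ will be a sum of terms $W_\xi$.

\medskip\noindent\emph{Definition of $W_\xi$.} On the fence in the direction $\xi$, mark points $z_k$ given by Lemma~\ref{lemmaFence}, with gaps between $1$ and $C$. By mollifying the function equal to $\frac12(C_1 + 2)(z - z_k)(z - z_{k+1})$ on $[z_k, z_{k+1}]$, we get a bounded function $f$ such that $f'' = C_1 + 2$ except within $1/3$ of the $z_k$.

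Write $X = \rho\xi + y\xi^\perp$. Consider a line given by $z = z_0 + \sigma\rho$ and an affine function $y(\rho)$. Assume that, for $\abs{\rho - \rho_*} \leq 1/10$, it satisfies $\abs y \leq 1/10$ and meets no tube of another type. Then $z$ stays at distance more than $1/3$ from the $z_k$ on this interval. Consequently, for some constant $\sigma_0$,
\begin{equation} \label{eqFence}
\abs\sigma \leq \sigma_0 \qquad \text{and} \qquad f''(z_0 + \sigma\rho_*) = C_1 + 2.
\end{equation}

Take $\tilde f$ and $\psi$ from Lemma~\ref{lemmaExtrapolation}. For a small $\omega > 0$, let $\chi_\omega(y) = \chi(\log\abs y / \log\omega)$, where $\chi$ increases from $0$ on $(-\infty, 1]$ to $1$ on $[2, +\infty)$. Thus $\chi_\omega = 1$ for $\abs y \leq \omega^2$ and $\chi_\omega = 0$ for $\abs y \geq \omega$. Set
\[ W_\xi = - \chi_\omega(y) \, \psi(\rho) \, \tilde f(z) / \varphi''(\rho), \qquad r_0 = \omega^2. \]
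For a horizontal axis, there is one fence for each $i \neq j$. We then complete the marks arbitrarily where $\theta_i = 0$, multiply the corresponding term by $\theta_i$, and sum over $i$. In a limit the $\theta_i$ are nonnegative constants, one of which is $1$, so this does not affect the estimates below.

\medskip\noindent\emph{One passage through a tube.} Consider a passage of a degenerate segment $\gamma$ through the tube, with $\eta > 0$, whose ends are outside the support of $W$. Here $Y = \pm(\partial_z - v_z v)/\eta$. So $\partial_Y^2$ is equal to $\eta^{-2}\partial_z^2$ up to derivatives along $\gamma$, and the contribution of $W_\xi$ to $B$ is
\begin{equation} \label{eqPassage}
-\frac1\eta \int (\partial_z^2 W_\xi) \Hess\varphi(\hat v, \hat v) \, dl,
\end{equation}
where $\hat v$ and $l$ are the unit direction and the arc length of the projection of $\gamma$ to the $X$-plane. The integrand is bounded independently of $\omega$. In what follows, $o(1)$ refers to $\omega \to 0$.

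If $\hat v$ makes an angle at least $\sqrt\omega$ with $\pm\xi$, the integral is $O(\sqrt\omega)$. Otherwise, if $\gamma$ meets the support of $W_\xi$, we parametrize it by $\rho$ as above, and $\Hess\varphi(\hat v, \hat v) = \varphi''(\rho) + o(1)$. For every nonzero affine function $y$ on $[1/2, 3/4]$, the integral of $\log(\max\abs y / \abs y)$ is bounded by a universal constant. So $\chi_\omega(y(\rho))$ differs from a constant $\bar\chi \in [0,1]$ by $O(1/\abs{\log\omega})$ in $L^1$, and~\eqref{eqPassage} is equal to
\[ \frac1\eta \Big( \bar\chi \int \psi(\rho) \tilde f''(z_0 + \sigma\rho) \, d\rho + o(1) \Big). \]
If $\gamma$ extends to $\rho = \rho_* + 1$, then~\eqref{eqFence} holds, and this is at least
\begin{equation} \label{eqGain}
\eta^{-1} \big( \bar\chi \, (C_1 + 3/2) - o(1) \big).
\end{equation}

\noindent\emph{Sum over the passages.} The sum of the $1/\eta$ over the passages of $\gamma$, except the first and the last one, is at most $\abs\gamma'$. For a bridge, the sum over all the passages is at most $\abs\gamma$.

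For a general degenerate segment, only a bounded number of passages lie within a bounded transverse distance of an end. Each of them contributes at least $-C$, where $C$ depends on $\omega$, because the integrand of $B$ is $O(\eta^2)$ and the passage lasts at most $2/\eta$. The other ones contribute at least $-o(1)\abs\gamma'$ in total. With Proposition~\ref{propw}, this proves the first inequality.

A bridge ends next to parallel axes. By Lemma~\ref{lemmaFence}, it therefore extends to $\rho_* + 1$ whenever this was needed above, and the total loss is $o(1)\abs\gamma$. If $\abs\gamma \geq L_0$, we conclude with~\eqref{eqBridge}. If $\abs\gamma < L_0$, consider the first passage, and the direction $\xi$ of the axis at the other end. Then $\abs y \leq r_0$ on $\gamma$, so $\bar\chi = 1$, and~\eqref{eqGain} is at least $C_1 + 1$. We conclude again with~\eqref{eqBridge}.
\end{proof}

\subsection{Lines parallel to an axis}

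It remains to treat the lines which follow an axis. For a large $\ell$, let $b_1(z) = \ell\sin(z/\ell)$; on each axis, $\ell$ is adjusted by $O(1/R)$ so that $b_1$ is well-defined. We write $\langle \cdot \rangle$ for the average over $[z, z + 2\pi\ell]$, with $X$ fixed. Near each axis, set
\[ w_1 = W + a_1(r) \, b_1(z) + a_2(r) \, b(z). \]
Here $a_1 = K_1 F(r - 1/8)$ for $r \leq 3/2$ and $a_1 = 0$ for $r \geq 2$, while $a_2 = K_2 F(r-1)$ for $r \leq 7$ and $a_2 = 0$ for $r \geq 8$.

\begin{prop} \label{propFinal}
The constants $K_1$, $K_2$ and $\ell$ may be chosen so that, with $h_* = dw^2 - 2w_1\Hess\varphi$:
\begin{enumerate}
\item $\Hess_X \langle (\partial_z w_1)^2 \rangle \geq c$ for $1/4 \leq r \leq 2$;
\item $B_{h_*}(\gamma) \geq c_2\abs\gamma' - C_2$ on every degenerate segment, for some $c_2, C_2 > 0$;
\item $B_{h_*}(\gamma) \geq 1$ on every bridge.
\end{enumerate}
\end{prop}
\begin{proof}
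Integrating the cross terms by parts, we get, with two derivatives in $X$,
\[ \langle (\partial_z w_1)^2 \rangle = \langle (\partial_z W)^2 \rangle + \tfrac12 a_1^2 + a_2^2 \, \langle b'^2 \rangle + O(1/\ell). \]
A large $K_1$ makes the Hessian of the first three terms positive on $[1/4, 3/2]$. Then a large $K_2$ makes it positive on $[3/2, 2]$. These choices do not depend on $\ell$, so Statement 1 holds for large $\ell$.

The term $a_2 b$ vanishes in the tubes. By the formula~\eqref{eqPassage}, the term $a_1b_1$ contributes $O(1/(\ell\eta))$ for each passage whose ends are in $\{r = 1\}$ or $\{r = r_0\}$. It contributes at least $-C(\ell)$ for the first and the last passage. So Statements 2 and 3 follow from Proposition~\ref{propW} when $\ell$ is large.
\end{proof}

\section{Bent spikes} \label{sectSpikes}

In this section we work with surfaces in $\R^3$. The Gaussian curvature is written $K$. For a function $u$ on the unit tangent bundle, $\dot u$ is its derivative along the geodesic flow.

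\subsection{Bending a cone}

Let $q \geq 10$ be an integer, and $\alpha_0 = \arcsin(1/2q)$. Let $\beta : [0,1] \to [0, \pi/2]$ be smooth, and constant near $0$ and near $1$. For constants $\Lambda$ and $\kappa$, we call \emph{bend} the annulus which meets the sphere of radius $l$ about the origin, for $s = \kappa\log l \in [0,1]$, along the circle with center in the direction $(\cos\beta(s), \sin\beta(s), 0)$ and with angular radius
\[ \alpha = \alpha_0 + \kappa e^{\Lambda s}. \]
Thus a bend is a cone whose axis turns slowly from one scale to the next. Its curvature has both signs in general, but the Riccati inequality still has a solution.

\begin{lemma} \label{lemmaBend}
If $\Lambda$ is large and then $\kappa$ is small, there is a smooth function $u$ on the unit tangent bundle of the bend, vanishing near the boundary, such that
\[ \dot u + u^2 + K < 0. \]
Moreover, $u$ and its derivative along the fibers are $O(\kappa/l)$.
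\end{lemma}
\begin{proof}
Let $\vartheta$ be the angle on each circle, measured from the direction in which its center moves when $\beta$ increases. Let $\psi$ be the angle of a unit tangent vector with $\partial_l$. On the exact cone of angle $\alpha_0$, the geodesic flow is
\[ \dot l = \cos\psi, \qquad \dot\psi = -\frac{\sin\psi}{l}, \qquad \dot\vartheta = \frac{2q\sin\psi}{l}, \]
so $l\sin\psi$ and $\vartheta + 2q\psi$ are invariant. Therefore the function
\[ u_0 = \frac{\sin\vartheta - \sin(\vartheta + 2q\psi)}{2q \, l \sin\psi} \]
satisfies $\dot u_0 = l^{-2}\cos\vartheta$ on this cone. It is smooth because $q$ is an integer.

On the bend, denote by a prime the derivative with respect to $\log l$, and set $u = \beta' u_0 \cot\alpha_0$. To first order in the derivatives of $\alpha$ and $\beta$, the normal curvature in the radial direction is $((\beta' + \beta'')\cos\vartheta + \alpha' + \alpha'')/l$. To order zero, the other principal curvature is $-\cot\alpha/l$. So, to first order,
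\[ l^2 K = -\cot\alpha \, \big( (\beta' + \beta'')\cos\vartheta + \alpha' + \alpha'' \big). \]
By scale invariance, $l^2(\dot u + u^2 + K)$ is a smooth function of $\vartheta$, $\psi$, $\alpha$ and the first two derivatives of $\alpha$ and $\beta$. It vanishes with these derivatives, and for $\alpha = \alpha_0$ its term in $\beta'$ cancels. Hence it is equal to
\[ -\alpha'\cot\alpha_0 + O\big( \abs{\alpha''} + \abs{\beta''} + \abs{\alpha - \alpha_0}(\abs{\alpha'} + \abs{\beta'}) + \alpha'^2 + \beta'^2 \big). \]
Since $\alpha' = \kappa^2\Lambda e^{\Lambda s}$, this is at most $\kappa^2 e^{\Lambda s}(C - \Lambda\cot\alpha_0) + O(\kappa^3)$, where $C$ does not depend on $\Lambda$.
\end{proof}

For a tangent vector $p \neq 0$, define the quadratic form
\[ U_p(Y) = u(p/\abs p) \, \abs{p \wedge Y}^2 / \abs p, \]
and let $U_0 = 0$. It is Lipschitz in $p$, with a constant $\operatorname{Lip} U = O(\kappa/l)$. On the bend, the Hessian of $l^2$ is twice the metric up to $O(\kappa)$. So, for small $\kappa$, every function $G = cl^2 + c'$ with $c > 0$ satisfies
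\begin{equation} \label{eqLip}
\Hess G > 0 \qquad \text{and} \qquad \Hess G \geq 8 \operatorname{Lip} U \cdot \abs{\nabla G}.
\end{equation}
These properties are preserved by similarities.

\subsection{Spikes along polygonal paths}

A \emph{leg} is a surface of revolution whose radius $\rho$ is a convex function of the coordinate $y$ along its axis, with $\rho' < 0$. It has $K \leq 0$, and we set $u = 0$ on it. Near its two boundary circles a bend is a leg, since $K < 0$ there.

\begin{lemma} \label{lemmaSpike}
Consider an embedded polygonal path in $\R^3$ which ends with a ray, and turns by at most $\pi/2$ at each vertex. Consider a short leg around the beginning of its first edge, of radius less than a tenth of the length of this edge, whose tangent planes meet the axis before the first vertex. Then this leg extends to an embedded surface $\Sigma$, called a \emph{spike}, made of one leg along each edge and one bend at each vertex. The part of $\Sigma$ beyond the first leg is as close to the path as we wish, and far on the ray, $\rho = e^{-y}$.
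\end{lemma}
\begin{proof}
Two germs of convex functions, at $y_0 < y_1$, can be joined by a smooth convex function as soon as the slope of the chord lies strictly between their slopes. At the first vertex, put a very small copy of a bend with a large $q$. Choose $\beta$ so that its outer end has the first edge as its axis, and its inner end has the backward prolongation of the second edge as its axis. The condition on the slopes holds, which gives the first leg.

The inner end of the bend is a leg which narrows in the direction of the second edge, and satisfies the assumptions for the rest of the path. So we may proceed by induction, and on the ray we join the last germ to $e^{-y}$. The surface is embedded near a vertex: outside the inner sphere of the bend, the next leg lies within the angle $2\alpha_0$ of the next edge, while the bend stays at an angle at least $\pi/2 - 2\alpha_0$ from this edge.
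\end{proof}

The part where $\rho = e^{-y}$ is the \emph{tail}, and \emph{outward} means away from the tail. A \emph{weight} is a function on $\Sigma$ of the following kind. On the legs, it is a function of the outward arc length with positive first and second derivatives. On each bend, it has the form $cl^2 + c'$ with $c > 0$. A weight has positive definite Hessian, and the gradients of two weights point in the same direction. A weight defined on a part of $\Sigma$ may always be extended outward by taking large slopes, and inward by taking small ones.

\section{Proof of Theorem~\ref{thmMain}} \label{sectProof}

\subsection{The hypersurface}

All the objects of Sections~\ref{sectObstacles} and~\ref{sectCorr} are now fixed, as functions of $R$. The construction depends on three parameters, chosen in this order: a small $\delta$, a large $R \geq \delta^{-15}$, and a large $R' \geq R^2$ such that $2\pi R'$ is a multiple of the period of $x$. We lift $N$ to a hypersurface of $\R^3 \times \R/2\pi R'\Z$, with the outward normal.

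\medskip\noindent\emph{Step 1: funnels.} Near each axis, $N$ is swept out by its \emph{cross-section} $\{z = 0\}$, a surface in a $3$-dimensional Euclidean space. The motion is the vertical translation for a vertical axis, and the rotation about $\nu_j$ for an axis of family $j$. By a modification of size $O(1/R)$ in $\{r \leq 1/2\}$, we make each cross-section a flat disk, with Euclidean coordinates $X$, for $r \leq 1/4$. Then we remove the sets $\{r < r_0/2\}$, and move the rest by $\delta\varphi$ along the normal. For $r_0/2 \leq r \leq 1/4$, the cross-section is now a leg.

\medskip\noindent\emph{Step 2: spikes.} Extend each of these legs to a spike by Lemma~\ref{lemmaSpike}, and sweep it by the same motion. We denote by $\Sigma$ the extended cross-section.

For an axis of family $j$, the path goes into the ball along the normal for a unit length, and then straight to the line $\R\nu_j$, perpendicularly to it. We use the same legs for all latitudes, and only rescale $\beta$, so that these spikes stay in a compact family independent of $R$. The last edge sweeps out a flat disk. These disks are far apart: those of different levels have different $x$, and those of the same level lie in parallel planes.

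For the vertical axes, the paths leave the ball along the normal for a unit length, then stay outside it, and end with rays in the direction $(-1, 0, 0)$. There are finitely many of them, and we choose them pairwise disjoint.

We map $\R^3 \times \R/2\pi R'\Z$ to $\R^4$ by
\[ \Phi(y_1, y_2, y_3, x) = \big( (R' + y_1)\cos(x/R'), \ (R' + y_1)\sin(x/R'), \ y_2, \ y_3 \big). \]
It is an embedding for $y_1 > -R'$, and it turns the vertical translation into a rotation. Thus the rays of the vertical spikes, stopped at $y_1 = -R'$, also sweep out disjoint flat disks.

\medskip\noindent\emph{Step 3: closing the tails.} On a tail, $\rho = ce^{\varrho}$, where $\varrho$ is the distance to the center of the disk. Replace this by $\rho = c(e^\varrho + \chi(\varrho)e^{-\varrho})$, where $\chi = 1$ on $[0,10]$ and $\chi = 0$ on $[20, +\infty)$. This function is even near $0$, so the tail becomes a smooth solid torus around the disk. For $\varrho > 0$ it satisfies
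\begin{equation} \label{eqTail}
\rho/2 \leq \rho'' \leq 2\rho, \qquad 0 < \rho' \leq 2\rho\min(1, \varrho).
\end{equation}
We obtain a closed embedded hypersurface $M_0 \subset \R^4$, with metric $g_0$. The solid tori which replace the sets $\{r \leq r_0\}$ are its \emph{ends}. By convention, $r \leq r_0$ on the ends.

\medskip\noindent\emph{Step 4: two weights.} Let $E_0(r)$ be a function with $E_0', E_0'' > 0$, such that $E_0'(r_0) \leq 1/10$, and $\Hess E_0 \geq K_0$ for $1/8 \leq r \leq 7$. The large constant $K_0$ will be chosen below, independently of $\delta$. For $r_0 \leq r \leq 7$, let $E = \delta^4 E_0$. Extend $E$ inward as a weight, with slopes so small that
\begin{equation} \label{eqE}
dE^2 \leq \tfrac14 \Hess E,
\end{equation}
and so that $E = c_E \rho + c'$ on the tail. (On a leg, \eqref{eqE} says that $1/E'$ grows inward at a rate at least $4$.) Fix a small $\rho_1 \leq c_E/16$ which is reached on the tail.

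Let $a_3 = F(\rho - \rho_1/2)$ on the tail, and extend $a_3^2$ outward as a weight up to the first leg. After multiplying it by a small constant, we may continue it as a weight so that $a_3 = r$ for $r_0 \leq r \leq 1/4$. Then we cut it off, so that $a_3 = 0$ for $r \geq 1/2$.

\medskip\noindent\emph{Step 5: corrugations.} Let $\epsilon = R^{-1/3}$ for the horizontal axes, and $\epsilon = R'^{-1/3}$ for the vertical ones. Before applying $\Phi$, move the hypersurface along its normal by
\[ f = \delta^2 w + \delta^3 w_1 + \epsilon \, a_3 \, b_1(z). \]
The result is our hypersurface $M$, with metric $g$. It is still embedded, because $\epsilon$ is chosen after the corresponding spikes. We identify $M$ with $M_0$, and use the quantity $H$ of Lemma~\ref{lemmaH}. Norms and gradients refer to $g_0$, and $Y$ is always a field which is $g$-orthogonal to a geodesic of $g$.

\subsection{Near the axes}

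\begin{prop} \label{propNear}
For a suitable $K_0$, if $\delta$ is small, then $R$ is large, and then $R'$ is large, the following holds. There are quadratic forms $Q_v$, depending in a Lipschitz way on the unit vector $v$ above $\{r \leq 7\}$, and $c > 0$, such that along every geodesic in this region
\[ H - \frac{d}{dt} Q_v(Y) \geq c\abs Y^2 \quad \text{almost everywhere.} \]
Moreover, $\abs{Q_v} \leq \delta^4/5$ for $r = r_0$, and $\abs{Q_v} \leq C_3\delta^4$ for $r_0 \leq r \leq 7$, where $C_3$ is independent of $\delta$, $R$ and $R'$.
\end{prop}
\begin{proof}
On the horizontal ends, we may ignore $\Phi$: once $R$ is fixed, it changes all the terms below by $O(1/R')$. Above a compact part of $\Sigma$, we have, with two derivatives,
\[ g_0 = g_\Sigma + dz^2 + O(\tau), \qquad g - g_0 = df^2 + k + O(\tau J). \]
Here $k = -2f \, \mathrm{II} + f^2 \, \mathrm{III}$, where $\mathrm{II}$ and $\mathrm{III}$ are the second and third fundamental forms of $\Sigma$. The important point is that $k(\partial_z, \cdot) = 0$. We write $\abs k$ for the size of $k$ and its first two derivatives. We write $J = J(X)$ for the supremum over $z$ of the size of $f$ and its first four derivatives at $(X,z)$. Finally, $\tau = \epsilon^3$ for $r \leq 1/4$, and $\tau = 1/R$ for $r \geq 1/4$.

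Let $V = \langle f_z^2 \rangle$, and $S = -\int_0^{2\pi\ell} (1 - \frac{s}{2\pi\ell}) f_z^2(X, z+s) \, ds$, so that $\partial_z S = f_z^2 - V$. Let $p = g(v, \cdot)$ be the momentum. Denote by the indices $\Sigma$ and $z$ the components of vectors and covectors, so that $\eta = \abs{v_\Sigma}$. We set
\[ Q_v(Y) = -p(\nabla E)\abs Y^2 + U_{p_\Sigma}(Y_\Sigma) + \tfrac12 \, p_z \Hess_\Sigma S \, (Y_\Sigma, Y_\Sigma). \]
The bounds on $Q$ are clear, since $U = 0$ for $r \geq r_0$, and $S = O(\epsilon^2)$ near $r = r_0$.

\medskip\noindent\emph{The main estimate.} First assume that $f = 0$ and $\tau = 0$. Viewing $Q$ as a symmetric operator, and writing $Y^\perp$ for the component of $Y_\Sigma$ orthogonal to $v_\Sigma$, we get
\begin{align*}
H - \tfrac{d}{dt} Q(Y) = {} & \abs{Z - QY}^2 - \eta^2 (\dot u + u^2 + K)\abs{Y^\perp}^2 \\
& + \big( \Hess E(v,v) - dE(v)^2 \big)\abs Y^2 + 2\eta u \, dE(v) \abs{Y^\perp}^2.
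\end{align*}
By Lemma~\ref{lemmaBend}, \eqref{eqLip} and~\eqref{eqE}, this is at least
\begin{equation} \label{eqBase}
\abs{Z - QY}^2 + \tfrac12 \Hess E(v,v) \abs Y^2.
\end{equation}

In general, let $\mathcal E = \abs k \eta^2 + J^2\eta + J^4 + \tau$. We say that a term is an \emph{error} if it is bounded by $C\mathcal E\abs Y^2$ plus a small multiple of $\abs{Z - QY}^2$. The geodesic equation reads $\nabla_v p = \frac12 (\nabla g)(v,v)$. Together with $g(Y,v) = 0$, it gives
\[ \nabla_v p_\Sigma = \tfrac12 v_z^2 \, \nabla_\Sigma f_z^2 + O(\mathcal E), \qquad \abs{p - v} = O(\abs k\eta + J^2 + \tau), \qquad \abs{v_z Y_z} = O(\eta + J^2 + \tau)\abs Y. \]
We also have $\abs Z \leq \abs{Z - QY} + C(\eta + J^2 + \tau)\abs Y$. Up to errors, the additional terms are the following.
\begin{itemize}
\item In~\eqref{eqH}, the first three terms only produce errors. The last one gives $\frac12 v_z^2 \Hess_\Sigma (f_z^2)(Y_\Sigma, Y_\Sigma)$.
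\item The derivative of the last term of $Q$ replaces $f_z^2$ by $V$ in this expression. It becomes at least $\frac12\mu\abs Y^2$, where $\mu \geq 0$ is the smallest eigenvalue of $\Hess_\Sigma V$.
\item The variation of $p$ in the first term of $Q$ gives $\frac12 v_z^2 \, dE(\nabla f_z^2) \abs Y^2$.
\item The variation of $p$ in the second term costs at most $\frac12 \operatorname{Lip} U \cdot \abs{\nabla_\Sigma f_z^2} \, \abs Y^2$. This only occurs on the bends, where $f_z^2 = \epsilon^2 a_3^2 \cos^2(z/\ell)$ and $V = \epsilon^2a_3^2/2$. By~\eqref{eqLip}, it is less than $\frac14\mu\abs Y^2$.
\end{itemize}
Therefore, when $J$, $\abs k$ and $\tau$ are small,
\begin{equation} \label{eqMain}
H - \tfrac{d}{dt} Q(Y) \geq \Big( \tfrac12 \Hess E(v_\Sigma, v_\Sigma) + \tfrac14\mu + \tfrac12 v_z^2 \, dE(\nabla f_z^2) - C\mathcal E \Big) \abs Y^2.
\end{equation}
The constant $C$ only depends on $\ell$ and on bounds for $\Sigma$, $u$ and $E$. We now consider three regions.

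\medskip\noindent\emph{The region $1/8 \leq r \leq 7$.} Here $C$ is independent of all the parameters, including $K_0$, as soon as $\delta$ is small. Since $w = 0$ in the tubes, $\abs k \leq C\delta^4$. The properties of $F$ and Proposition~\ref{propFinal} give:
\[ \begin{array}{llll}
1/8 \leq r \leq 1/4: & f = (\delta^3a_1 + \epsilon r)b_1, & \mu \geq c(\delta^3a_1 + \epsilon)^2, & J \leq C(\delta^3\sqrt{a_1} + \epsilon); \\[2pt]
1/4 \leq r \leq 2: & f = \delta^3w_1 + O(\delta^5), & \mu \geq c\delta^6, & J \leq C\delta^3; \\[2pt]
2 \leq r \leq 7: & f = (\delta^2a + \delta^3a_2)b, & \mu \geq c(\delta^2a + \delta^3)^2, & J \leq C(\delta^2\sqrt a + \delta^3).
\end{array} \]
In the three cases, $J^4 \leq C\delta^4\mu$ and $\tau \leq C\delta\mu$. Hence $C\mathcal E \leq \mu/8 + C'\delta^4\eta^2$ for small $\delta$, where $C'$ is independent of $K_0$. We choose $K_0 = 4C'$. The term $dE(\nabla f_z^2)$ is nonnegative in the first and third cases, and is $O(\delta^{10})$ in the second one. So the right-hand side of~\eqref{eqMain} is at least $\mu\abs Y^2/16$.

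\medskip\noindent\emph{From $r = 1/8$ to the circle $\rho = \rho_1$ of the tail.} Here $f = \epsilon a_3 b_1$, where $a_3^2$ is a weight, and $\epsilon \to 0$ while $\Sigma$, $u$, $E$ and $a_3$ stay in a compact family. We have $\Hess E \geq c$, $\mu \geq c\epsilon^2$ and $dE(\nabla f_z^2) \geq 0$. On the other hand, $\mathcal E \leq C(\epsilon\eta^2 + \epsilon^2\eta + \epsilon^3) \leq C\epsilon(\eta^2 + \epsilon^2)$. So the right-hand side of~\eqref{eqMain} is positive definite for small $\epsilon$.

\medskip\noindent\emph{The part $\rho \leq \rho_1$ of the tail.} Here we use the exact metric $g_0$. Its principal directions are the profile, the circle of radius $\varrho$ and the circle of radius $\rho$; denote by $v_1, v_2, v_3$ the components of $v$. The first two principal curvatures are positive, at most $\rho''$ and $\rho'/\varrho$, and the third one is negative. Since $\rho'$ is small,
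\[ \Hess\rho \, (v,v) \geq \tfrac12 \big( \rho'' v_1^2 + (\rho'/\varrho) v_2^2 + (\rho'^2/\rho) v_3^2 \big). \]
By the Gauss equation and~\eqref{eqTail},
\[ g_0(\mathcal R_0(v,Y)Y, v) \leq \frac{\rho''\rho'}{\varrho}(v_1^2 + v_2^2)\abs Y^2 \leq 4\rho \Hess\rho \, (v,v)\abs Y^2 \leq \tfrac14 \Hess E(v,v)\abs Y^2. \]
Thus, for $f = 0$, the lower bound~\eqref{eqBase} holds without error, with the Hessian of $g_0$. This Hessian is positive, except when $\varrho = 0$ and $v$ is tangent to the third direction. In that case, all the planes which contain $v$ have negative curvature. This proves the inequality where $f = 0$.

On the remaining part $\rho_1/2 \leq \rho \leq \rho_1$, we have $\rho'/\varrho \geq c\tau$, so that $\Hess E(v,v) \geq c(\eta^2 + \tau)$. The additional terms are computed as before. Since they all contain $f$, the term $\tau$ in $\mathcal E$ is replaced by $\tau J$. We have $dE(\nabla f_z^2) \geq 0$, $\mu \geq c\epsilon^2a_3^2$ and $J \leq C\epsilon\sqrt{a_3}$, so that $J^4 \leq C\epsilon^2\mu$. The errors are therefore $O(\epsilon)(\eta^2 + \mu + \tau)$, and they are absorbed for small $\epsilon$.
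\end{proof}

\subsection{Away from the axes}

With the constants of Propositions~\ref{propFinal} and~\ref{propNear}, choose $\eta_1 > 0$ and then $L$ such that
\[ c_2/\eta_1 - C_2 \geq 2C_3 + 1, \qquad L = 25/\eta_1. \]
They do not depend on $\delta$. Let $\mathcal N$ be the closed set of unit vectors such that either $r \leq r_0$, or $r \leq 6$ and $\eta \leq \eta_1$. A \emph{flight} is a geodesic segment of length at most $2L$, whose velocity avoids $\mathcal N$ except possibly at its ends, and which satisfies one of the following conditions:
\begin{enumerate}
\item its length is at least $L$;
\item both its ends are in $\mathcal N$, and it leaves the region $\{r \leq 7\}$.
\end{enumerate}

\begin{prop} \label{propFlight}
If $\delta$ is small, $R \geq \delta^{-15}$ and $R' \geq R^2$, then for every flight and every orthogonal field $Y$ along it,
\[ \int H \, dt \ \geq \ \delta^5 \int \abs Y^2 \, dt + \sum \abs{Q_v(Y)}, \]
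where the sum is taken over the ends of the flight which lie in $\mathcal N$.
\end{prop}
\begin{proof}
Consider a sequence of counterexamples with $\delta \to 0$, normalized by $\max\abs Y = 1$. Flights lie in $\{r \geq r_0\}$. In this region, identified with a part of $N$, we have smoothly
\[ g_0 = g_N + \delta^2 d\varphi^2 + O(1/R), \qquad g = g_0 + \delta^4 h_* + O(\delta^5). \]
After extraction, $N$ converges to a limit, and the flights converge to a segment $\gamma$ of length at least $1$.

Up to $O(1/R)$, the curvature of $g_0$ vanishes outside the tubes, and in a tube it is that of $\Sigma \times \R$, with $K \leq -c\delta^2\abs{\varphi'\varphi''}$. So~\eqref{eqH} gives
\begin{equation} \label{eqFlight}
H \geq \tfrac12\abs Z^2 + c\delta^2\abs{\varphi'\varphi''} \, \abs{v_\Sigma \wedge Y_\Sigma}^2 + \tfrac12\delta^4 (\nabla^2_{Y,Y} h_*)(v,v) - C\delta^5.
\end{equation}
By assumption, $\int H \leq C\delta^4$. Hence $\int \abs Z^2 \to 0$, and after extraction $Y$ converges uniformly to a constant unit vector orthogonal to $\gamma$. Moreover, the integral of $\abs{\varphi'\varphi''} \, \abs{v_\Sigma \wedge Y_\Sigma}^2$ tends to $0$. Since $\varphi'\varphi''$ does not vanish in the tubes, $\gamma$ is degenerate. Dividing~\eqref{eqFlight} by $\delta^4$, we obtain
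\[ B_{h_*}(\gamma) \leq \limsup \ \delta^{-4}\sum\abs{Q_v(Y)} \leq 2C_3. \]
By Proposition~\ref{propFinal}, this implies $\abs\gamma' < 1/\eta_1$. After extraction, one of three cases occurs.
\begin{enumerate}
\item The flights have length at least $L$. Since $\eta \geq \eta_1$ wherever $\gamma$ is in $\{r < 6\}$, its initial and final portions have length at most $12/\eta_1$ each. So $\abs\gamma' \geq 1/\eta_1$.
\item The flights leave $\{r \leq 7\}$, and one end satisfies $r \leq 6$ and $\eta \leq \eta_1$. Then $\gamma$ needs a time at least $1/\eta_1$ to go from $r = 6$ to $r = 7$. So $\abs\gamma' \geq 1/\eta_1$ again.
\item The flights leave $\{r \leq 7\}$, and both ends satisfy $r = r_0$. Since the tubes are convex, $\gamma$ is a bridge, so $B_{h_*}(\gamma) \geq 1$. But $\delta^{-4}\sum\abs{Q_v(Y)} \leq 2/5$.
\end{enumerate}
Each case is contradictory.
\end{proof}

\subsection{End of the proof}

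Choose $\delta$, $R$ and $R'$ so that Propositions~\ref{propNear} and~\ref{propFlight} hold. Consider a geodesic of $M$, and the open set of times at which its velocity is not in $\mathcal N$. We keep the components of this set during which it leaves $\{r \leq 7\}$; they have length at least $1$. Those which are longer than $2L$, possibly infinite, are cut into pieces of length between $L$ and $2L$. We obtain a locally finite family of flights.

At all other times, the geodesic is in $\{r \leq 7\}$. Let $Y$ be a compactly supported orthogonal field. Integrating Proposition~\ref{propNear} between the flights produces boundary terms $\pm Q_v(Y)$, at ends of flights which lie in $\mathcal N$. Proposition~\ref{propFlight} absorbs them. Hence
\[ I(Y) = \int H \, dt \geq \min(c, \delta^5) \int \abs Y^2 \, dt, \]
and the geodesic flow of $M$ is Anosov by Proposition~\ref{propIndex}.

It remains to estimate the Betti number. Let $\Omega$ be the compact domain bounded by $M$, and $n_h$ the number of horizontal axes. The domain $\Omega$ is obtained from $B^3 \times \mathbb S^1$ by removing neighbourhoods of $n_h$ properly embedded disks, and by attaching one $2$-handle for each point of $\mathcal P$. Its Euler characteristic is therefore $\abs{\mathcal P} - n_h$. Since $M$ is connected, $b_3(\Omega) = 0$, so $b_1(\Omega) \geq n_h - \abs{\mathcal P}$. The Mayer--Vietoris sequence in $\mathbb S^4$ gives $b_1(M) \geq b_1(\Omega)$. When $R' \to \infty$ with $R$ fixed, $\mathcal P$ does not change and $n_h \to \infty$. Theorem~\ref{thmMain} is proved. \qed

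\section{Applications} \label{sectAppl}

We prove Corollary~\ref{corAppl}. Let $M$ be given by Theorem~\ref{thmMain}. Anosov flows form a $C^1$-open set~\cite{Ano}, so every metric which is $C^2$-close to that of $M$ has an Anosov geodesic flow.

\subsection{Algebraic hypersurfaces}

On a closed tubular neighbourhood of $M$, approximate the signed distance to $M$ by a polynomial in the $C^3$ topology. The zero set of this polynomial has a smooth component which is $C^3$-close to $M$, so its induced metric is $C^2$-close to that of $M$.

\subsection{Other ambient spaces}

Take normal coordinates at a point of a Riemannian $4$-manifold, and consider the hypersurface $\lambda M$ in these coordinates. Its induced metric, divided by $\lambda^2$, converges smoothly to that of $M$ as $\lambda \to 0$. Hence its geodesic flow is Anosov for small $\lambda$. \qed

\end{document}
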